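\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{question}{Question}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\sg}{\sigma}

\title{\large\bf THE CROSSING NUMBER OF TWISTED KNOTS\\ AND CLOSED 3-BRAIDS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract.}
We prove that when any two strands of any knot are twisted
non-trivially, the crossing number eventually grows by exactly two
with each full twist. It follows that crossing number is additive for
the sum of an arbitrary knot and a sufficiently large $(2,m)$-torus
knot. We also determine the crossing number of hyperbolic closed
3-braids whose odd exponents are sufficiently large. For these knots
we answer a question of Stoimenow and again obtain additivity with an
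arbitrary summand.

\section{Introduction and results}

The crossing number $c(K)$ is known for alternating knots
\cite{Ka,Mu2,Th}, for adequate knots \cite{LT,Th2} and for torus knots
\cite{Mu3}. In each case a lower bound coming from a link polynomial,
or from the genus and braid index, happens to be sharp. The same
bounds give additivity under connected sum when \emph{both} summands
lie in a suitable class (see also \cite{Di,Gr,KL}). For arbitrary
summands Lackenby \cite{La} proved additivity up to a constant factor.

Closed 3-braids already show the limits of this approach. Stoimenow
\cite{St} proved that their skein polynomial determines their genus,
bounded their crossing number in terms of the genus, and classified
the alternating ones. He asked whether every non-alternating knot of
braid index 3 has even crossing number \cite[question 1]{St}. This
would follow if such a knot always had a minimal diagram that is a
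closed 3-braid.

In this paper we use polynomial bounds that are sharp only up to a
bounded error. We show that they force a minimal diagram to have
boundedly many twist regions. The geometry of the knot exterior then
identifies these regions, and this removes the error.

A \emph{twisting disk} for a knot $K$ is a disk $F$ meeting $K$
transversely in two interior points. The two strands may be parallel
or antiparallel. The disk is \emph{trivial} if its boundary $C$ bounds
a disk disjoint from $K$. Let $K_n$ be the result of $n$ full twists
along $F$.

\begin{theorem}\label{th1}
For every knot $K$ and every non-trivial twisting disk there are
integers $a_+$ and $a_-$ such that
\[
c(K_n)=2n+a_+\qquad\mbox{and}\qquad c(K_{-n})=2n+a_-
\]
for all sufficiently large $n$.
\end{theorem}

The closest earlier work is that of Baker and Motegi \cite{BM}. They
conjecture that under twisting along $\eta$ strands $c(K_n)/n$ tends
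to $\eta(\eta-1)$. They prove this for coherently oriented strands,
and for $\eta=2$ under an additional hypothesis. Theorem \ref{th1}
settles the case $\eta=2$ in full and replaces the limit by an exact
formula. It applies, for instance, to the $(2,m)$-cables and the
twisted doubles of any knot.

The proof gives information on the minimal diagrams themselves. This
yields additivity with no hypothesis on one of the summands.

\begin{theorem}\label{th2}
For every knot $K$ and every odd $m$ with $|m|$ sufficiently large,
\[
c(K\#T_{2,m})=c(K)+|m|.
\]
\end{theorem}

A closed 3-braid knot is hyperbolic unless it is a torus knot or a sum
of two $(2,k)$-torus knots, and in these cases its crossing number is
known. By Murasugi's normal form \cite{Mu1}, a hyperbolic one is the
closure $\hat\beta$ of a braid
\begin{equation}\label{nf}
\beta=\Delta^{2d}\,\sg_1^{-a_1}\sg_2^{b_1}\cdots\sg_1^{-a_r}\sg_2^{b_r},
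\qquad d\in\mathbb Z,\quad r,a_i,b_i\ge1,
\end{equation}
where $\Delta=\sg_1\sg_2\sg_1$. We call the $a_i$ and $b_i$ the
\emph{exponents} of $\beta$, and put
\[
a=\sum a_i,\qquad b=\sum b_i,\qquad
\ell(\beta)=|a-2d|+|b+2d|+2|d|.
\]

\begin{theorem}\label{th3}
For every knot $K$ and all $d$ and $r$ there is a number $m_0$ with
the following property. If $\beta$ is as in \eqref{nf}, $\hat\beta$ is
a hyperbolic knot, and every odd exponent of $\beta$ is at least
$m_0$, then
\[
c(K\#\hat\beta)=c(K)+\ell(\beta).
\]
Moreover $c(\hat\beta)=\ell(\beta)$, this number is even, and it is
attained by a closed 3-braid diagram.
\end{theorem}

When $a$ and $b$ are large compared with $|d|$, the Jones polynomial
of $\hat\beta$ has span $a+b$, whereas $\ell(\beta)=a+b+2|d|$. So the
classical bound misses by $2|d|$. Some restriction on the exponents is
needed: $\Delta^2\sg_1^{-3}\sg_2$ has $\ell=6$ and closes to the knot
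$5_2$.

Our results have two limitations. The thresholds come from compactness
arguments and are not explicit. Also, theorem \ref{th3} answers
Stoimenow's question for a set of exponents of density one for each
$d$ and $r$, but not for all 3-braids.

\section{The proof of theorem \ref{th1}}

For a diagram $D$ we write $c(D)$ for the number of crossings, and
$c_\pm(D)$ for the numbers of positive and negative ones. We write
$s_B(D)$ for the number of circles obtained by giving every crossing
the 1-smoothing (or $B$-smoothing). The \emph{state graph} has these
circles as vertices and the crossings as edges. For a knot diagram it
is connected, so $s_B(D)\le c(D)+1$. A \emph{twist region} is a maximal
chain of crossings joined by alternating bigons. It is crossed by an
obvious twisting disk, whose boundary we call its \emph{circle}.

Let $\sg$ be the one-crossing 2-string tangle whose 0-smoothing is the
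identity tangle $I$ and whose 1-smoothing is the cup-cap tangle $U$.
Cutting along $F$ presents $K$ as the closure around $C$ of a tangle
diagram $T$, with $u$ crossings say. Passing to the mirror image if
necessary, it suffices to treat the knots $K_n$, $n>0$, given by the
closures $E_n$ of $T\sg^{2n}$.

\begin{lemma}\label{lkh}
There is a constant $\kappa$ such that, for all large $n$, every
diagram $D$ of $K_n$ satisfies $s_B(D)\ge 6n-2c(D)-\kappa$.
\end{lemma}

\begin{proof}
We use Khovanov homology over $\mathbb C$. By its construction,
$Kh^{i,j}(D)\neq0$ implies
\begin{equation}\label{range}
i\ge -c_-(D)\qquad\mbox{and}\qquad j\le s_B(D)+2c(D)-3c_-(D).
\end{equation}
Put $e=c_-(E_n)$. We find one non-zero group with $i$ small and one
with $j$ large.

Take Bar-Natan's complex of $T$ with dotted cobordisms, deloop it, and
cancel all isomorphisms \cite{BN}. This gives a homotopy equivalent
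complex $B$, in cube degrees $0,\dots,u$, whose objects are shifted
copies of $I$ and $U$. All its components $I\to I$ lie in the ideal
generated by dots.

Xie and Zhang \cite{XZ} proved that the annular Khovanov homology of a
link in a solid torus is concentrated in annular degree $0$ only if
the link lies in a ball. Since $F$ is non-trivial, $K$ does not lie in
a ball in the exterior of $C$. The annular closure of $U$ is an
inessential circle, so $I$ must occur in $B$. Let $h\le u$ be the
least degree in which it occurs.

Filter the complex of $E_n$ by the degree in $B$. On the first page of
the spectral sequence, each object $O$ of $B$ contributes the homology
of the closure of $O\sg^{2n}$. For $O=U$ this is a diagram of the
unknot with $2n$ kinks, and its homology lies in cube degree $2n$. For
$O=I$ the homology lies in cube degrees $\ge0$. In degree $0$ it
contains $x\otimes x$, the generator with both circles dotted.

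Take this class on a copy of $I$ in degree $h$, and let $2n>u$. The
first differential vanishes on it, because dots annihilate it and the
copies of $U$ have no homology in degree $0$. The higher differentials
land in negative degrees, so they vanish too. A differential reaching
this class would start on a copy of $U$ in a cube degree less than
$u$, where there is no homology. The class therefore survives, and
$Kh^{h-e,*}(K_n)\ne0$. By \eqref{range},
\begin{equation}\label{neg}
c_-(D)\ge e-u.
\end{equation}

Next consider the Euler characteristic. In the unnormalized bracket we
have $\sg=I-qU$, and so
\[
\sg^{2n}=I+\frac{q^{4n}-1}{q+q^{-1}}\,U.
\]
The bracket of the closure of $TU$ is non-zero, as is that of any
link. Hence the bracket of $E_n$ has a term of degree at least
$4n-\kappa'$, for a constant $\kappa'$. Normalization shifts degrees by
$2n+u-3e$. So \eqref{range} gives
\[
s_B(D)+2c(D)-3c_-(D)\ge 6n+u-3e-\kappa'.
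\]
Together with \eqref{neg} this proves the lemma.
\end{proof}

\begin{lemma}\label{lfew}
The difference $c(K_n)-2n$ is bounded, and so is the number of twist
regions in minimal diagrams of the knots $K_n$.
\end{lemma}

\begin{proof}
Clearly $c(K_n)\le2n+u$. Lemma \ref{lkh} and $s_B\le c+1$ give
$c(K_n)\ge 2n-(\kappa+1)/3$. For a minimal diagram they also give
$c-s_B\le 3u+\kappa$, so the state graph has bounded first Betti
number.

A minimal diagram has no nugatory crossing. Hence no state circle has
valence 1, and a circle of valence 2 has both crossings on the same
side, so that it bounds an alternating bigon. A connected graph with
bounded Betti number and no vertex of valence 1 consists of boundedly
many chains of edges joined at vertices of valence 2. Each chain lies
in one twist region.
\end{proof}

A \emph{twisting system} is a knot $J$ together with disjoint twisting
disks, bounded by circles $C_1,\dots,C_k$. These circles form an
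unlink. Write $J(\mathbf n)$ for the knot obtained by $n_i$ full twists
along the $i$-th disk, and $M$ for the exterior of
$J\cup C_1\cup\dots\cup C_k$. The exterior of $J(\mathbf n)$ is a Dehn
filling of $M$, and we denote the cores of the filling again by $C_i$.

We call the system \emph{reduced} if no $C_i$ has a longitude bounding
a disk in $M$, and no two of the circles have longitudes cobounding an
annulus in $M$. Then $M$ is irreducible, since a sphere splitting some
circles off $J$ would provide such a disk.

\begin{lemma}\label{lsys}
Suppose that a sequence of knots has minimal diagrams with a bounded
number of twist regions. Then a subsequence has the form
$J(\mathbf n)$ for one reduced system, with all $|n_i|\to\infty$.
Moreover, its knots have minimal diagrams in which each $C_i$ is the
circle of a twist region whose length tends to infinity.
\end{lemma}

\begin{proof}
Shortening each region to one or two crossings leaves finitely many
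diagrams. So we may assume that the diagrams differ only in the
lengths of their regions, and that each length is constant or tends to
infinity with constant parity. The regions of the second kind define a
twisting system.

If a longitude of one of its circles bounded a disk in $M$, we could
delete crossings from that region without changing the knot. This
contradicts minimality. If two circles have parallel longitudes, we can
move all but a constant number of twists from one region to the other.
This does not change the knot, and by minimality no crossings cancel.
The new minimal diagrams have one growing region fewer. Repeating this
gives a reduced system.
\end{proof}

We now describe how the circles sit in the exterior of $J(\mathbf n)$.
Related analyses of JSJ decompositions appear in \cite{Bu,Pu}. Consider
the JSJ piece of $M$ adjacent to $C_i$. We call $C_i$
\emph{hyperbolic} if this piece is hyperbolic. Otherwise the piece is
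Seifert fibered. We then call $C_i$ \emph{flat} if its longitude is a
fiber, and \emph{singular} if not.

\begin{lemma}\label{ljsj}
For a reduced system let all $|n_i|$ tend to infinity, and let $E$ be
the exterior of $J(\mathbf n)$. Eventually the following holds.
\begin{enumerate}
\item[(a)] The JSJ pieces of $E$ are the filled pieces of $M$, except
that a piece with a flat circle may become $T^2\times I$ and is then
discarded. If $E$ is hyperbolic, so is $M$.
\item[(b)] The hyperbolic circles become geodesics whose lengths tend
to $0$. All other primitive closed geodesics in the hyperbolic pieces
have length bounded below. The singular circles become exceptional
fibers whose multiplicities tend to infinity. All other multiplicities
are bounded.
\item[(c)] A flat circle $C_i$ is isotopic to the meridian of a knotted
solid torus $V_i$ containing $J(\mathbf n)$. Here $\partial V_i$ is the
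boundary torus of the piece of $C_i$ that faces the knot, and it is
essential in $E$. The piece $X_i$ adjacent to it inside $V_i$ contains
no flat circle. If $X_i$ is Seifert fibered, its fiber is not the
meridian of $V_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
For hyperbolic pieces we use Thurston's hyperbolic Dehn filling theorem
\cite{T}, which also gives the statement on geodesics. For a singular
circle, the distance between the filling slope and the fiber tends to
infinity. This gives the statement on multiplicities. It also shows
that a Seifert piece without flat circles keeps a base orbifold of
negative Euler characteristic, and hence incompressible boundary.

Let $Y$ be the piece of a flat circle $C_i$. Two regular fibers of $Y$
have linking number $0$. A regular fiber which is a $(p,q)$-curve on
the boundary of a tubular neighborhood of a knot has linking number
$pq$ with a parallel fiber. Hence $pq=0$ for every such description.
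In particular $Y$ has no exceptional fiber. Being contained in $S^3$,
it is the product of a circle with a planar surface.

If $Y$ were adjacent to another circle $C_j$, the fiber would be its
longitude, because $\lk(C_i,C_j)=0$. This is impossible in a reduced
system. If $Y$ were adjacent to $J$, the fiber would be the longitude
of $J$, because $\lk(C_i,J)$ is even. Then $J$ would be parallel to
$C_i$, and the whole link would be an unlink, contrary to
irreducibility. So $Y$ has at least two further boundary tori, all in
the interior of $M$. The filling slope at $C_i$ meets the fiber once.
Thus the filled piece is again a product with incompressible boundary,
and $C_i$ is a fiber of it.

All JSJ tori of $M$ therefore remain incompressible in $E$. Each of them
bounds a knotted solid torus containing $J(\mathbf n)$. The only
unknotted essential curve on the boundary of a knotted solid torus is
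its meridian. As $C_i$ is unknotted, it is the meridian of $V_i$.
Adjacent Seifert pieces of $M$ have different fibers, so the fiber of
$X_i$, if there is one, is not this meridian. It is then knotted, so
$X_i$ has no flat circle. In particular $X_i$ does not become a
product, and $\partial V_i$ is essential. This proves (c).

Finally, suppose that $Y$ becomes $T^2\times I$. Its two neighbors are
then glued by a map that contains an $n_i$-fold Dehn twist along the
fiber of $Y$. Their own fibers, if any, differ from that of $Y$, so
they do not match for large $|n_i|$. This proves (a).
\end{proof}

\begin{proposition}\label{pvis}
For all large $n$ the knot $K_n$ has a minimal diagram with a twist
region of at least three crossings whose circle is isotopic to $C$ in
the complement of $K_n$. Lengthening this region by two crossings gives
$K_{n+1}$, and shortening it by two gives $K_{n-1}$.
\end{proposition}

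\begin{proof}
It suffices to prove this for some members of any infinite sequence of
values of $n$. By lemmas \ref{lfew} and \ref{lsys} we may assume that
$K_n=J(\mathbf n')$ for a reduced system whose circles $C'_j$ belong to
growing twist regions of minimal diagrams. The system $(K,F)$ is
reduced as well. So lemma \ref{ljsj} describes the exterior $E$ of
$K_n$ in two ways, and we compare them using the uniqueness of the JSJ
decomposition, of hyperbolic structures and of Seifert fibrations.

If $C$ is hyperbolic or singular, part (b) shows that $C$ is isotopic
to some $C'_j$.

Suppose that $C$ is flat. Then the pieces of $E$ do not depend on $n$
as abstract manifolds, so by (b) all the $C'_j$ are flat too. Let $V$
and $X$ be the solid torus and the piece that (c) associates with $C$.
Measure the preferred longitude of $V$ as a slope on $\partial X$: use
its normalized length on the cusp if $X$ is hyperbolic, and its
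intersection number with the fiber otherwise. Each twist along $C$
adds a meridian of $V$ to this longitude. By (c), the measure tends to
infinity with $n$.

Now look at $X$ from the second system. It is not the piece of a flat
circle, because such a piece has the meridian of $V$ as its fiber. So
$X$ is an unfilled piece. If no $C'_j$ lay outside $V$, then $X$ and
everything outside $V$ would be unaffected by the twisting, and the
measure would be bounded. Hence some $C'_j$ lies outside $V$, and its
solid torus $V'_j$ contains $V$.

The wrapping number of $K_n$ in $V$ is non-zero and even. The wrapping
number of $K_n$ in $V'_j$ is at most $2$, by an innermost disk argument
applied to the twisting disk of $C'_j$. Wrapping numbers are
multiplicative \cite{Sc}, so $V$ has wrapping number $1$ in $V'_j$. The
meridians of $V$ and $V'_j$ are therefore isotopic in $E$. Thus $C$ is
isotopic to $C'_j$ in this case also.

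Shortening the region of $C'_j$ by $2k$ crossings gives a diagram of
$K_{n+\varepsilon k}$ with $c(K_n)-2k$ crossings, where
$\varepsilon=\pm1$ does not depend on $k$. As the region is arbitrarily
long, the first statement of lemma \ref{lfew} forces $\varepsilon=-1$.
\end{proof}

\begin{proof}[Proof of theorem \ref{th1}]
For all large $n$, proposition \ref{pvis} gives
$c(K_{n+1})\le c(K_n)+2$ and $c(K_{n-1})\le c(K_n)-2$. So $c(K_n)-2n$
is eventually constant. The mirror image gives the statement for
$K_{-n}$.
\end{proof}

\section{Applications to connected sums}

For a link $L$ let $\lambda(L)$ be the sum of the absolute values of the
pairwise linking numbers. Every diagram of $L$ has at least
$2\lambda(L)$ crossings between distinct components. Once a twist region
has been identified in a minimal diagram, we can add one crossing to it
and apply this bound to the resulting link.

\begin{lemma}\label{lsum}
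Let $J$ be a non-trivial knot with a reduced twisting system in which
$\lk(C_i,J)=\pm2$ for all $i$. Suppose that every incompressible annulus
in $M$ bounded by meridians of $J$ is boundary parallel. Form $K\#J$
inside a tubular neighborhood $N$ of $J$, and let $F'_i$ be any disjoint
twisting disks for $K\#J$ with $\partial F'_i=C_i$.

Then the $F'_i$ can be isotoped to be twisting disks for $J$ as well.
Suppose that half twists along some of them turn $J$ into a link $L$
with unknotted components, and turn $K\#J$ into $L'$. Then
\[
c(L')\ge c(K)+2\lambda(L).
\]
\end{lemma}

\begin{proof}
We may assume that $K$ is non-trivial. The torus $\partial N$ and the
punctured disks are incompressible in the exterior of
$(K\#J)\cup\bigcup C_i$. Isotope the disks to meet $\partial N$
minimally. Each intersection curve is then essential in both surfaces.
It lies in a disk, so it is unknotted, and hence it is a meridian of
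$N$. It therefore links the knot once and encloses exactly one puncture
of its disk.

If several curves enclosed the same puncture, two consecutive ones
would bound an annulus in $M$. This annulus is boundary parallel,
contrary to minimality. So each $F'_i$ meets $N$ in two meridian disks,
each punctured once. This proves the first statement.

These meridian disks cut $N$ into balls, each containing one arc, and
the knot types of the arcs add up to $K$. Thus $L'$ has the same linking
numbers as $L$, and the connected sum of its components is $K$. In any
diagram of $L'$ the self-crossings of the components number at least
$c(K)$, and the other crossings at least $2\lambda(L)$.
\end{proof}

\begin{proof}[Proof of theorem \ref{th2}]
By taking mirror images we may assume $m>0$. Only the lower bound needs
proof. The knots $K\#T_{2,m}$ form a twist family whose circle $C$ is
the axis of the closed 2-braid. For large $m$, proposition \ref{pvis}
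gives a minimal diagram with a twist region whose disk $F'$ is bounded
by $C$.

The exterior of $T_{2,m}\cup C$ is Seifert fibered, and the meridian of
$T_{2,m}$ is not a fiber. So lemma \ref{lsum} applies and makes $F'$ a
twisting disk for $T_{2,m}$. It is then a horizontal surface in this
exterior, isotopic to a page of the closed braid. A half twist along it
turns $T_{2,m}$ into $T_{2,m+1}$, and it adds at most one crossing to
the diagram. Hence $c(K\#T_{2,m})+1\ge c(K)+m+1$.
\end{proof}

\section{The crossing number of closed 3-braids}

The upper bound in theorem \ref{th3} is elementary. Suppose $d\ge0$;
the other case is its mirror image. The braid $\Delta$ can be moved
through a word, interchanging $\sg_1$ and $\sg_2$, and
$\Delta\sg_i^{-1}$ has length $2$. Using each of the $2d$ factors
$\Delta$ to absorb a negative letter, as long as one is left, we get a
word of length
\[
a+b+6d-2\min(a,2d)=\ell(\beta).
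\]
This length has the parity of the exponent sum of $\beta$, which is even
when $\hat\beta$ is a knot.

If all exponents are even, $\hat\beta$ has three unknotted components,
with linking numbers $d-a/2$, $d+b/2$ and $d$. In that case
\begin{equation}\label{even}
2\lambda(\hat\beta)=\ell(\beta).
\end{equation}
We will reduce theorem \ref{th3} to this equality.

Lemma \ref{lfew} is not available now, since twisting of both signs
occurs. We replace it by an estimate for the Jones polynomial $V$ at
positive real arguments. This rests on the following standard fact about
products of contractions (compare \cite{AA}).

\begin{lemma}\label{lcon}
Given finitely many symmetric operators on a Euclidean space, with
eigenvalues in $(-1,1]$, there is $\theta<1$ with the following
property. Any product of them has norm at most $\theta$ on the
orthogonal complement of the common fixed space of its factors.
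\end{lemma}

\begin{proof}
We use induction on the number of distinct factors, starting from the
empty product. Write the product as $W''AW'$, where $W'$ involves all
the factors that occur except $A$. Let $H$ be their common fixed space.
Then $W'$ is the identity on $H$, preserves $H^\perp$, and has norm at
most some $\theta'<1$ there. The operators $Z$ with these three
properties form a compact set. For each of them, $\|AZx\|=\|x\|$ implies
$x\in H$ and $Ax=x$. So on the orthogonal complement of the vectors
satisfying these two conditions, $\|AZ\|$ is bounded away from $1$.
Finally, $\|W''\|\le1$.
\end{proof}

Fix $t>1$. On $(\mathbb R^2)^{\otimes s}$ there are orthogonal
projections $p_1,\dots,p_{s-1}$ such that $p_i$ and $p_j$ commute for
$|i-j|>1$, and
\begin{equation}\label{tl}
p_ip_{i\pm1}p_i=\tau p_i,\qquad \tau=t/(1+t)^2 .
\end{equation}
The formula $\rho(\sg_i)=1-(1+t)p_i$ defines a representation of $B_s$.
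For a braid $\gamma$ with exponent sum $e$ we have
$V_{\hat\gamma}(t)=\pm t^{e/2}\phi(\rho(\gamma))$, where $\phi$ is a
linear functional depending only on $s$ and $t$ \cite{Jo}.

\begin{lemma}\label{lnorm}
Fix $t>1$ and $\varepsilon>0$. Consider knot diagrams $D$ that have a
bounded number of Seifert circles and satisfy
\[
|V_D(t)\,V_D(t^{-1})|\ge\varepsilon\,t^{c(D)}.
\]
Then their number of twist regions is bounded.
\end{lemma}

\begin{proof}
Let $D$ have $s$ Seifert circles. Vogel's algorithm \cite{Vo} turns it
into the closure of a word $\gamma$ in $B_s$ by at most $s^2$ second
Reidemeister moves. The operators
\[
-t^{-1}\rho(\sg_i)=p_i-t^{-1}(1-p_i),\qquad
\rho(\sg_i^{-1})=(1-p_i)-t^{-1}p_i
\]
are as in lemma \ref{lcon}. Their fixed spaces are the image and the
kernel of $p_i$.

Call a subword \emph{bad} if it contains letters with adjacent indices,
or two mutually inverse letters. By \eqref{tl}, the operators of $\sg_i$
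and $\sg_{i\pm1}$ have no common non-zero fixed vector. The same holds
for $\sg_i$ and $\sg_{i\pm1}^{-1}$, and clearly for $\sg_i$ and
$\sg_i^{-1}$. So for a bad subword, either its own operators or those of
its mirror image have a product of norm at most $\theta$.

Suppose $\gamma$ contains $k$ disjoint bad subwords. Estimate $V_D(t)$
using $\gamma$, and $V_D(t^{-1})$ using its mirror image. The factors
$t^{\pm e/2}$ cancel, and we obtain
\[
|V_D(t)\,V_D(t^{-1})|\le \mbox{const}\cdot t^{c(D)}\,\theta^k .
\]
So $k$ is bounded. Cutting greedily, we can write $\gamma$ as a product
of boundedly many subwords that are not bad. Each of these is a product
of commuting powers of generators, and so meets at most $s$ twist
regions. Undoing the Reidemeister moves affects only boundedly many
crossings and bigons.
\end{proof}

\begin{proof}[Proof of theorem \ref{th3}]
It remains to prove $c(K\#\hat\beta)\ge c(K)+\ell(\beta)$. The value of
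$c(\hat\beta)$ then follows by applying this also with the unknot in
place of $K$.

Suppose that no $m_0$ exists. Then there is a sequence of braids
$\beta$, with fixed $d$ and $r$ and odd exponents tending to infinity,
such that minimal diagrams $D$ of the knots $K\#\hat\beta$ satisfy
\begin{equation}\label{contra}
c(D)<c(K)+\ell(\beta)\le a+b+\mbox{const}.
\end{equation}
After passing to a subsequence, each exponent is either constant and
even, or tends to infinity with constant parity. At least one exponent
is odd, since $\hat\beta$ is a knot.

\smallskip\noindent
\emph{Step 1. The diagrams $D$ have boundedly many twist regions.}

Let $\psi$ be the reduced Burau representation of $B_3$. For $t>0$ we
may write $\psi(\sg_i)=1-(1+t)p_i$, where $p_1$ and $p_2$ are now
orthogonal projections onto lines in the plane, with $\tr p_1p_2=\tau$.
We have $\psi(\Delta^2)=t^3$ and, with $e=6d+b-a$,
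\begin{equation}\label{jones}
V_{\hat\beta}(t)=\pm t^{e/2}\bigl(t+t^{-1}+\tr\psi(\beta)\bigr)
\end{equation}
by \cite{Jo}. Moreover $\tr\psi(\beta)=t^{3d}(-t)^b\,h_\beta(t)$, where
\[
h_\beta(t)=\tr\prod_{i=1}^r
\bigl(1-p_1+(-t)^{-a_i}p_1\bigr)\bigl(p_2+(-t)^{-b_i}(1-p_2)\bigr).
\]
As $t\to\infty$ the two lines become perpendicular, so
$h_\beta(t)\to1$.

Put $t=q^2$. The skein polynomial $P(v,q-q^{-1})$ of $\hat\beta$ equals
$v^e$ times a linear combination of $q^e$, $(-q)^{-e}$ and
$\pm q^{-e}\tr\psi(\beta)$. The three coefficients lie in
$\mathbb Q(q)[v^{\pm1}]$, do not depend on $\beta$, and are linearly
independent over $\mathbb Q(q)$ \cite{Jo}. The third quantity has degree
$6d+2b-e=a+b$ in $q$. Hence
\[
\max\deg_zP_{K\#\hat\beta}\ge a+b-\mbox{const}.
\]
If $D$ has $s$ Seifert circles, Morton's inequality \cite{Mo} states
that $\max\deg_zP\le c(D)-s+1$. With \eqref{contra} this shows that $s$
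is bounded.

Along our sequence, $h_\beta(t)$ converges for $t>1$ to a rational
function $h(t)$, and $h(t)\to1$ as $t\to\infty$. At least one factor of
the product converges to a projection of rank one, and the others have
norm at most $1$. So $|h(t)|\le1$ for $t>1$. By \eqref{jones}, the
quantity $t^{-e/2-b}|V_{\hat\beta}(t)|$ converges to $|t^{3d}h(t)|$ if
$b\to\infty$, and to
\[
\bigl|(-t)^{-b}(t+t^{-1})+t^{3d}h(t)\bigr|
\]
if $b$ is constant. Neither limit vanishes identically; for the second,
let $t\to1$.

The same argument applies to the mirror image, which interchanges $a$
and $b$ and changes the sign of $e$. Choose $t>1$ such that both limits,
and also $V_K(t^{\pm1})$, are non-zero. Then for some $\varepsilon>0$ we
eventually have
\[
|V_D(t)\,V_D(t^{-1})|\ge\varepsilon\,t^{a+b}.
\]
By \eqref{contra} and lemma \ref{lnorm}, step 1 is complete.

\smallskip\noindent
\emph{Step 2. The growing syllables of $\beta$ appear in $D$.}

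The syllables with growing exponents define a twisting system for the
knots $\hat\beta$, with disks $F_i$, circles $C_i$ and exterior $M$. We
claim that it is reduced. No circle bounds a disk in $M$, since each
links $\hat\beta$ twice. If two circles were parallel, adding $k$ full
twists to one syllable and removing $k$ from the other would not change
the knot. By \eqref{jones}, the determinant of $\hat\beta$ is
\[
\left|\,2-(-1)^d\,\tr\prod_{i=1}^r
\begin{pmatrix}1&a_i\\0&1\end{pmatrix}
\begin{pmatrix}1&0\\b_i&1\end{pmatrix}\right| .
\]
The trace is affine in each exponent and has non-negative coefficients.
Any two exponents occur together in one of its monomials. So it would be
a polynomial of degree exactly $2$ in $k$, and the determinant would not
be constant. This proves the claim.

By lemma \ref{ljsj}, $M$ is hyperbolic. The exterior of $\hat\beta$ is a
JSJ piece of the exterior of $K\#\hat\beta$, and the other pieces do not
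change along the sequence. So the $C_i$ are exactly the geodesics whose
lengths tend to $0$.

By step 1 we can apply lemma \ref{lsys} to the diagrams $D$, and then
lemma \ref{ljsj}(b) to the resulting system. We may therefore assume
that, after an isotopy, the $C_i$ are simultaneously the circles of
twist regions of $D$. Let $F'_i$ be the disks of these regions. By lemma
\ref{lsum} we may regard them as twisting disks for $\hat\beta$.

\smallskip\noindent
\emph{Step 3. Making the exponents even.}

Let $k$ be the number of odd exponents. Half twists along the
corresponding disks $F_i$ increase each of them by one and give a braid
$\beta^*$ with even exponents. As the odd exponents are large,
$\ell(\beta^*)=\ell(\beta)+k$. Let $L$ be the link obtained by making
the same half twists along the disks $F'_i$ instead. We show that $L$
has unknotted components and that
$\lambda(L)=\lambda(\hat\beta^*)$.

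The punctured disks $F_i$ and $F'_j$ are incompressible thrice-punctured
spheres in $M$, so we may take them totally geodesic \cite{Ad}. They
have the same slopes on all cusps they share. They also contain no
simple closed geodesic, so a curve of intersection would have to run
into a cusp. Hence any two of them are disjoint or equal. We can thus
replace the $F_i$ by the $F'_i$ one at a time.

If $F_i\neq F'_i$, the two disks bound a ball. At each stage the link
meets this ball in two arcs running from one disk to the other, and
possibly in closed components. Moving the half twist from $F_i$ to
$F'_i$ rotates the contents of the ball through $\pi$, which is a
mutation interchanging the two arcs.

This mutation preserves the linking number of the components through
the two arcs, if these are distinct. For each closed component in the
ball, it interchanges the linking numbers with these two components. All
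other linking numbers are unchanged, so $\lambda$ is preserved. The
components also remain unknotted. Indeed, if the arcs lie on different
unknotted components, both arcs are unknotted. If they lie on the same
component, we use that a mutant of the unknot is the unknot.

Finally, making the half twists along the $F'_i$ in $D$ gives a diagram
with at most $c(D)+k$ crossings. Lemma \ref{lsum} and \eqref{even} yield
\[
c(D)+k\ge c(K)+2\lambda(L)=c(K)+\ell(\beta)+k .
\]
This contradicts \eqref{contra}.
\end{proof}

\section{Problems}

A positive answer to the following would settle Stoimenow's question
completely.

\begin{question}
Is $c(\hat\beta)=\ell(\beta)$ for every braid \eqref{nf} that closes to
a non-alternating knot?
\end{question}

Our two ways of bounding the number of twist regions both rely on the
fact that twisting two strands makes the Jones polynomial or Khovanov
homology grow as fast as possible. Twisting more strands does not have
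this property.

\begin{question}
If $\eta\ge3$ strands are twisted, where $\eta$ is the wrapping number,
is $c(K_n)-\eta(\eta-1)n$ eventually constant?
\end{question}

\begin{question}
Can the threshold in theorem \ref{th2} be bounded by an explicit
function of $c(K)$? Can the one in theorem \ref{th3} be chosen
independently of $r$?
\end{question}

\end{document}
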